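\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[On Bounded Solutions of Hamilton-Jacobi Equations]{On Uniqueness and Non-uniqueness of Bounded Solutions in $\R^N$ for Hamilton-Jacobi Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which growth $|p|^m$ of the Hamiltonian the equation $u_t-\nu\Delta u+H(Du)=0$ in $\R^N$, $N\geq2$, always has a unique bounded solution when the initial datum is bounded and continuous, but not uniformly continuous. The answer is $m<3$ if $\nu>0$, and $m=1$ if $\nu=0$. In particular, the equation $u_t-\Delta u=u_xu_y^2$ has a continuum of bounded solutions, smooth up to $t=0$, with the same initial datum. We also treat first-order Isaacs equations with two unbounded controls, a case left open by Da Lio and Ley: (i) if $H$ is a quadratic form, comparison holds only if $H$ is semidefinite, (ii) the equation $u_t+|D_xu|^2-|D_yu|^2=0$ in $\R^2\times\R^2$ has several bounded continuous viscosity solutions with the same smooth datum.
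\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This article deals with {\em bounded solutions} of the Cauchy problem
$$
(CP)\qquad u_t-\nu\Delta u+H(Du)=0\quad\hbox{in }\R^N\times(0,+\infty),\qquad u(\cdot,0)=u_0 ,
$$
where $\nu\in\{0,1\}$, $H:\R^N\to\R$ is continuous with $H(0)=0$, and $u_0$ belongs to the space $C_b$ of bounded continuous functions. Any positive viscosity can be reduced to $\nu=1$ by a change of time scale. A {\em solution} always means a bounded, continuous viscosity solution in $\R^N\times[0,+\infty)$. We measure the growth of $H$ by an exponent $m\geq1$ for which
$$
(H_m)\qquad |H(p)-H(p')|\leq C(1+|p|+|p'|)^{m-1}|p-p'|\quad\hbox{for all }p,p'\in\R^N .
$$

When $u_0$ lies in the space $BUC$ of bounded {\em uniformly} continuous functions, it is classical that $(CP)$ has a unique solution for every $H$. The question is whether uniform continuity is really needed. We show that it is, for $N\geq 2$, and we find the critical exponents.
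\begin{itemize}
\item If $\nu=1$, uniqueness holds for $m<3$. For $m=3$ there may be a continuum of bounded solutions in $C^\infty(\R^N\times[0,+\infty))$.
\item If $\nu=0$, uniqueness holds for $m=1$ and may fail for every $m>1$.
\item If $\nu=0$ and $H$ is a quadratic form, the comparison principle holds if and only if $H$ is semidefinite. If $H$ has two positive and two negative eigenvalues, even continuous solutions are not unique.
\end{itemize}
The {\em viscous} and the {\em first-order} cases raise different difficulties. With viscosity, compactness is free, but at $m=3$ the nonlinearity has to compete with the diffusion at the same scale. Without viscosity, the main task is to keep the solutions continuous.

The closest earlier results are those of Da Lio and Ley \cite{DL1} and Richou \cite{Ri}. In \cite{DL1}, comparison is proved for Bellman-Isaacs equations in which one of the two controls is unbounded. The model with two unbounded controls,
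$$
w_t-\tfrac12|\Sigma_1Dw|^2+\tfrac12|\Sigma_2Dw|^2=0,
$$
is treated there if one of the two terms is predominant or if $N=1$, and the remaining case is left open. Our third result settles it negatively, already for constant matrices and bounded functions. In \cite{Ri}, superquadratic nonconvex Hamiltonians are allowed, but $|Du_0|$ must grow at most like $|x|^{1/(m-1)}$. Our first result says that, for bounded data, no condition on $Du_0$ is needed below cubic growth, and that some condition is unavoidable from cubic growth on. The positive half is a short consequence of a gradient bound of known type. The counterexamples are, to our knowledge, new.

All the difficulty is located at infinity. Our data consist of a chain of zones in which they oscillate faster and faster. If the solution is close to a constant $c$ at the ends of a zone, the nonlinearity replaces the oscillations by $c$ in the whole zone within a very short time, and this sets off the next zone. The delays are summable, so an arbitrary constant comes in from infinity instantly. In the cubic case we control this process by a barrier obtained from a transformation of Hopf-Cole type.

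Let us recall the background. For {\em first-order} equations, uniqueness in $BUC$ goes back to Crandall and Lions \cite{CL1} (see also \cite{CEL}). Ishii \cite{Is} and Crandall and Lions \cite{CL2} went beyond this class by balancing the regularity of $H$ against that of the solutions. Convexity of $H$ allows one to dispense with such conditions, as in Alvarez \cite{Al} and Bardi and Da Lio \cite{BD}.

For {\em second-order} equations, Kobylanski \cite{Ko} proved uniqueness of bounded solutions under quadratic growth. For faster growth, we refer to Gilding, Guedda and Kersner \cite{GGK} for pure powers, to Da Lio and Ley \cite{DL2} for convex Hamiltonians, and to Davini \cite{Da} for nonconvex ones with $BUC$ data. Delbaen, Hu and Bao \cite{DHB} showed that superquadratic backward stochastic equations are ill-posed in general, but solvable in the Markovian convex case.

Non-uniqueness coming from infinity is familiar from the example of Tychonoff \cite{Ty}, whose solutions are unbounded, and from that of Kruzhkov and Panov \cite{KP} for conservation laws, whose flux is not locally Lipschitz. Here the solutions are bounded and $H$ can be a polynomial. We do not settle the case $N=1$ beyond the positive results of Section~\ref{Gen}.

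The plan is as follows. Section~\ref{Gen} collects the general properties of $(CP)$ and the uniqueness results. Section~\ref{NU} contains the counterexamples in the plane, first with and then without viscosity. Quadratic Hamiltonians are studied in Section~\ref{LQ}, and the gradient bound is proved in the Appendix.

\section{General Results for the Cauchy Problem and Sufficient Conditions for Uniqueness}\label{Gen}

Throughout the paper, $\|\cdot\|$ is the supremum norm, and sub and supersolutions are understood in the viscosity sense.

\subsection{Uniformly continuous data}

We rely on the following classical result (see \cite[Theorem 2.1]{GGIS} for the comparison, and \cite{CIL} for Perron's method and stability).

\begin{theorem}\label{classical}
Let $H$ be continuous.

(i) For $g\in BUC$, there is a uniformly continuous solution $S_tg$ with datum $g$. If $u$ is a bounded upper semicontinuous subsolution and $v$ a bounded lower semicontinuous supersolution in $\R^N\times[0,T)$ with $u(\cdot,0)\leq g\leq v(\cdot,0)$, then $u\leq S_tg\leq v$.

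(ii) Let $\Omega\subset\R^N$ be open, and let $u,v\in BUC(\bar\Omega\times[0,T])$ be a sub and a supersolution in $\Omega\times(0,T)$. If $u\leq v$ on the parabolic boundary, then $u\leq v$.
\end{theorem}

Thus $S_t$ is an order preserving semigroup of contractions, which commutes with translations and with the addition of constants. It preserves periodicity and Lipschitz constants. Moreover
\begin{equation}\label{short}
\|S_tg-g\|\leq t\,\|\nu\Delta g-H(Dg)\|,\qquad\hbox{resp.}\quad \|S_tg-g\|\leq t\max_{|p|\leq L}|H(p)|,
\end{equation}
if $g$ is smooth with bounded derivatives, resp.\ if $\nu=0$ and $g$ is $L$-Lipschitz.

Let $u_0\in C_b$ with $|u_0|\leq M$, and let $\zeta_R$ be a continuous, compactly supported function with values in $[0,1]$, equal to $1$ in the ball $B_R$. The functions
$$
h_R^\pm:=\zeta_Ru_0\pm(1-\zeta_R)M
$$
are in $BUC$, and every solution $u$ of $(CP)$ satisfies
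\begin{equation}\label{sandwich}
S_th_R^-\leq u(\cdot,t)\leq S_th_R^+ .
\end{equation}
The same bounds allow us to build solutions out of truncated data.

\begin{lemma}\label{glue}
Let $u_0\in C_b$ and $g_k\in BUC$ ($k\geq k_0$) be bounded by $1$. Assume that, on any given compact set, $g_k=u_0$ for $k$ large enough, and that there are $0<\tau_k\leq2^{-k}$ with
$$
\|S_{\tau_k}g_k-S_{\tau_k}g_{k-1}\|\leq2^{-k-1}\quad\hbox{for }k>k_0 .
$$
Then $S_tg_k$ converges to a solution $u$ of $(CP)$, and $\|u(\cdot,t)-S_tg_k\|\leq2^{-k-1}$ for $t\geq2^{-k}$. In particular $u(\cdot,t)\in BUC$ for $t>0$.
\end{lemma}
\begin{proof}
By contraction, $\|S_tg_j-S_tg_{j-1}\|\leq2^{-j-1}$ for $t\geq\tau_j$. Summing over $j>k$ gives the convergence and the estimate, and $u$ solves the equation for $t>0$ by stability. For each $R$ we have $h_R^-\leq g_k\leq h_R^+$ when $k$ is large. Hence $u$ satisfies \eqref{sandwich}, so it attains $u_0$ continuously.
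\end{proof}

\subsection{Uniqueness below the critical growth}

\begin{theorem}\label{uni}
Assume $(H_m)$, with $m<3$ if $\nu=1$ and $m=1$ if $\nu=0$. Then $(CP)$ has exactly one solution for every $u_0\in C_b$.
\end{theorem}
\begin{proof}
Let $g,h\in BUC$ be bounded by $M$ and equal in $B_R$, with $R\geq2M$. Set $\eps=2M/R$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\beta(t)=C(2+2M/\sqrt t)^{m-1}$. Since $m<3$, $\beta$ is integrable near $0$. We claim that
$$
v(x,t):=S_th(x)+\eps\Big(\langle x\rangle+Nt+\int_0^t\beta\Big)
$$
is a supersolution. Indeed $\Delta\langle x\rangle\leq N$, and the perturbation changes the gradient by at most $\eps\leq1$. It therefore changes the value of $H$ by at most $\eps\beta(t)$. This is clear if $m=1$, and follows from the bound $|DS_th|\leq M/\sqrt t$ of Theorem~\ref{grad} if $\nu=1$.

Now $\min(v,M)$ is a bounded supersolution which is above $g$ at $t=0$. Exchanging the roles of $g$ and $h$, we get
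$$
|S_tg-S_th|(x)\leq\frac{2M}{R}\Big(\langle x\rangle+Nt+\int_0^t\beta\Big).
$$
Hence $S_th_R^+$ and $S_th_R^-$ converge locally uniformly to the same limit as $R\to+\infty$. This limit is a solution, and it is the only one by \eqref{sandwich}.
\end{proof}

\subsection{Coercive Hamiltonians}

The next observation explains why our first-order examples are not coercive. It rests on a standard device, the sup-convolution in time (see, for instance, \cite{Ba}).

\begin{proposition}
If $\nu=0$ and $H(p)\to+\infty$ as $|p|\to+\infty$, then $(CP)$ has at most one solution for every $u_0\in C_b$.
\end{proposition}
\begin{proof}
Let $u,v$ be two solutions and let $\kappa=-\min H$, so that $u_t\leq\kappa$. Fix $h>0$ and $\lambda>2\|u\|/h$. The function
$$
\tilde u(x,t):=\max_{0\leq r\leq h}\{u(x,t+h-r)-\lambda r\}
$$
is a subsolution, and the maximum is attained at some $r<h$. Thus $\tilde u(x,t+s)\geq\tilde u(x,t)-\lambda s$ for small $s>0$. It follows that $H(D\tilde u)\leq\lambda$, so $\tilde u$ is Lipschitz continuous by coercivity. Since $\tilde u(\cdot,0)-\kappa h\leq u_0$, Theorem~\ref{classical} gives $u(x,t+h)\leq\tilde u(x,t)\leq v(x,t)+\kappa h$. We let $h\to0$ and then exchange $u$ and $v$.
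\end{proof}

\section{Non-uniqueness results for the Cauchy problem}\label{NU}

In this section $N=2$, the space variables are $(x,y)$ and the gradient variables are $(p,q)$. The two cases share the same initial datum, up to the choice of its frequencies, but they need separate proofs.

\subsection{The initial datum}

For $k\geq1$, set $r_k=\log k$ and $\delta_k=16^{-k}$. Note that $r_k+4\delta_k<r_{k+1}$. We fix
\begin{itemize}
\item a smooth nonincreasing function $\theta_k(x)$, equal to $1$ for $x\leq r_k$ and to $0$ for $x\geq r_k+\delta_k$;
\item a smooth function $\sigma_k:\R\to[-1,1]$ with $\sigma_k(Y+\frac12)=-\sigma_k(Y)$ and $\sigma_k=-1$ on $[\delta_k,\frac12-\delta_k]$.
\end{itemize}
Given positive integers $n_k$, to be chosen inductively, we put $\varphi_k(y)=\sigma_k(n_ky)$, $\theta_0=0$ and
\begin{equation}\label{datum}
u_0(x,y):=\sum_{j\geq1}(\theta_j-\theta_{j-1})(x)\,\varphi_j(y).
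\end{equation}
This function is smooth, $1$-periodic in $y$ and bounded by $1$. For $c\in[-1,1]$, its truncations are
$$
g_k^\pm:=\sum_{j=1}^k(\theta_j-\theta_{j-1})\varphi_j\pm(1-\theta_k),\qquad g_k^c:=\min\big(g_k^+,\max(c,g_k^-)\big).
$$
They are Lipschitz continuous and depend only on $n_1,\dots,n_k$. They are equal to $u_0$ for $x\leq r_k$, and $g_k^c=c$ for $x\geq r_k+\delta_k$. We also have
\begin{equation}\label{order}
g_k^-\leq g_K^c\leq g_k^+\quad\hbox{for }K\geq k,
\end{equation}
and, for $k\geq 2$,
\begin{equation}\label{lowenv}
g_k^-=-1+\theta_k(1+\varphi_k)\quad\hbox{for }x\geq r_{k-1}+\delta_{k-1}.
\end{equation}
Finally, if $x\leq r_k$ and $\varphi_k(y)=-1$, then $u_0(x,y)=g_{k-1}^-(x,y)$.

\subsection{The Viscous Case}

We consider the equation
\begin{equation}\label{cubic}
u_t-\Delta u=u_x\,u_y^2\quad\hbox{in }\R^2\times(0,+\infty),
\end{equation}
whose Hamiltonian $H(p,q)=-pq^2$ satisfies $(H_3)$.

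\begin{theorem}\label{main-visc}
The integers $n_k$ can be chosen in such a way that, for every $c\in(-1,1)$, Equation~\eqref{cubic} has a solution $u^c\in C^\infty(\R^2\times[0,+\infty))$ with $|u^c|\leq1$, $u^c(\cdot,0)=u_0$ and
$$
\lim_{x\to+\infty}u^c(x,y,t)=c\quad\hbox{uniformly in $y$, for every }t>0 .
$$
\end{theorem}

The proof is an iteration of the following lemma, which carries an upper bound across the $k$-th zone. We use the notations $\erf z=\frac2{\sqrt\pi}\int_0^ze^{-r^2}dr$ and
$$
\mu_k:=8\delta_k+e^{-\sqrt k},\qquad \eps_k:=4k^{1/4}\sqrt{\delta_k}+\mu_k+2^{-k}.
$$
The important point is that $\sum\eps_k<+\infty$, although $r_k\to+\infty$.

\begin{lemma}\label{relay}
Let $k\geq9$ and let $n_1,\dots,n_{k-1}$ be given. There is $s_k>0$ such that, for all $n_k$ large enough, the following holds with $\tau_k=s_k/n_k^2$. If $\gamma\geq-1+4k^{-1/4}$ and if $w\in BUC$ is $1$-periodic in $y$, bounded by $1$ and satisfies
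$$
w\leq u_0+k^{-1/4}\quad\hbox{for }x\leq r_k,\qquad w\leq\gamma+\theta_k(1+\varphi_k)\quad\hbox{for }x\geq r_k,
$$
then
$$
S_{\tau_k}w\leq\gamma+\eps_k+\theta_{k-1}(1+\varphi_{k-1})\quad\hbox{for }x\geq r_{k-1}.
$$
\end{lemma}
\begin{proof}
We write $n=n_k$, $\delta=\delta_k$ and $A=k^{1/4}$.

\smallskip
{\em Step 1. The fast profile.} Let $Z_0$ be a smooth $1$-periodic function with values in $[-A,\delta^{-1/2}]$, equal to $-A$ on $[2\delta,\frac12-2\delta]$ and to $\delta^{-1/2}$ outside $[\delta,\frac12-\delta]+\Z$. Let $W(Y,s)$ solve $W_s=W_{YY}$ with $W(\cdot,0)=\erf Z_0$. Since $W$ stays in a compact subset of $(-1,1)$, the function $Z:=\erf^{-1}W$ is smooth, $Z$ and $Z_Y$ are bounded, and $Z\geq-A$. From $\erf''z=-2z\erf'z$ we obtain
\begin{equation}\label{eqZ}
Z_s-Z_{YY}+2ZZ_Y^2=0 .
\end{equation}
As $s\to+\infty$, $W$ converges uniformly to its mean value, which is less than
$$
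(\tfrac12+4\delta)-(\tfrac12-4\delta)\erf A\leq8\delta+e^{-A^2}=\mu_k .
$$
Since $\mu_k\leq\frac12$ and $\erf z\geq z$ on $[0,\frac12]$, there is $s_k>0$, depending only on $k$, with $Z(\cdot,s_k)\leq\mu_k$.

\smallskip
{\em Step 2. The barrier.} On $I:=[r_{k-1}-\delta,r_k+2\delta]$ we set $\rho(x):=2\sqrt{r_k+3\delta-x}$. Then $\rho\rho'=-2$ and
\begin{equation}\label{rho}
2\sqrt\delta\leq\rho\leq3k^{-1/2}\leq1\quad\hbox{in }I,\qquad\rho\leq4\sqrt\delta\quad\hbox{for }x\geq r_k .
\end{equation}
Let $\psi(x)$ be smooth and nonincreasing, with $\psi(r_{k-1}-\delta)=2$ and $\psi=0$ for $x\geq r_{k-1}$. We define
\begin{align*}
F(x,y)&:=\gamma+4A\sqrt\delta+\theta_{k-1}(x)(1+\varphi_{k-1}(y))+\psi(x),\\
b(x,y,t)&:=F(x,y)+\rho(x)Z(ny,n^2t)+\Lambda nt .
\end{align*}
Because $F_x\leq0$, we have
$$
-b_xb_y^2\geq-\rho'Z\,(F_y+n\rho Z_Y)^2=2n^2\rho ZZ_Y^2-\rho'Z\,(2n\rho F_yZ_Y+F_y^2).
$$
By \eqref{eqZ} the terms of order $n^2$ cancel, and
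$$
b_t-\Delta b-b_xb_y^2\geq\Lambda n-\Delta F-\rho''Z-\rho'Z\,(2n\rho F_yZ_Y+F_y^2).
$$
We can therefore fix $\Lambda\geq2\|\theta_k''\|$, independent of $n$, $\gamma$ and $w$, such that $b$ is a strict supersolution in $I\times\R\times(0,+\infty)$.

\smallskip
{\em Step 3. Comparison.} Let $v:=S_tw\leq1$. Our assumptions give $w\leq\gamma+2\theta_k(x-\delta)$ in $\R^2$. The nonlinearity vanishes on functions of $x$ alone, so \eqref{short} yields
\begin{equation}\label{right}
v\leq\gamma+\Lambda t\quad\hbox{for }x\geq r_k+2\delta .
\end{equation}
By \eqref{rho} and the lower bound on $\gamma$,
\begin{equation}\label{twobounds}
\gamma+\rho Z\geq-1+k^{-1/4}\quad\hbox{in }I,\qquad4A\sqrt\delta+\rho Z\geq0\quad\hbox{for }x\geq r_k .
\end{equation}
Hence $b\geq1\geq v$ at the left end of $I$, and $b\geq\gamma+\Lambda t\geq v$ at its right end. At $t=0$ there are three cases.
\begin{itemize}
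\item If $ny\notin[\delta,\frac12-\delta]+\Z$, then $\rho Z\geq2$ and $b\geq1\geq w$.
\item If $\varphi_k(y)=-1$ and $x\geq r_k$, then $w\leq\gamma\leq b$ by \eqref{twobounds}.
\item If $\varphi_k(y)=-1$ and $x\leq r_k$, then $u_0=g_{k-1}^-$, and \eqref{lowenv} and \eqref{twobounds} give $w\leq-1+\theta_{k-1}(1+\varphi_{k-1})+k^{-1/4}\leq b$.
\end{itemize}
Both functions are periodic in $y$, so the maximum principle on the compact set $I\times(\R/\Z)\times[0,\tau_k]$ gives $v\leq b$. At time $\tau_k$ we have $\rho Z\leq\mu_k$, and $\Lambda n\tau_k=\Lambda s_k/n\leq2^{-k}$ for $n$ large. This proves the claim for $r_{k-1}\leq x\leq r_k+2\delta$. For larger $x$ it follows from \eqref{right}.
\end{proof}

Equation~\eqref{cubic} is invariant under $u\mapsto-u$, and $-\sigma_k$ is a translate of $\sigma_k$. The lemma therefore remains true when all the $\varphi_j$ are replaced by $-\varphi_j$, which provides the corresponding lower bounds.

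\begin{proof}[Proof of Theorem~\ref{main-visc}]
The functions $g_k^\pm$ are smooth with bounded derivatives. By \eqref{short}, $\|S_tg_k^\pm-g_k^\pm\|\leq C_kt$, where $C_k$ depends only on $n_1,\dots,n_k$. We take $n_1=\dots=n_8=1$. For $k\geq9$, we choose $n_k$ so large that Lemma~\ref{relay} and its symmetric version apply and that $\tau_k\leq2^{-k}(1+\max_{j<k}C_j)^{-1}$. Then
$$
t_k:=\sum_{j>k}\tau_j\quad\hbox{satisfies}\quad t_k\leq2^{-k},\quad C_kt_k\leq2^{-k}.
$$

Fix $c\in(-1,1)$ and $k_1$ with $|c|\leq1-4k_1^{-1/4}$, and set $v_K:=S_tg_K^c$. By \eqref{order}, for $K\geq k$,
\begin{equation}\label{vK}
S_tg_k^-\leq v_K\leq S_tg_k^+ .
\end{equation}
In particular $|v_K-u_0|\leq2^{-k}\leq k^{-1/4}$ for $x\leq r_k$ and $t\leq t_k$. We claim that, for $k_1\leq k\leq K$,
$$
v_K(\cdot,\tau_{k+1}+\dots+\tau_K)\leq c+\sum_{k<j\leq K}\eps_j+\theta_k(1+\varphi_k)\quad\hbox{for }x\geq r_k .
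$$
For $k=K$ this follows from $g_K^c\leq\max(c,g_K^-)$ and \eqref{lowenv}, and Lemma~\ref{relay} is the step from $k$ to $k-1$.

Let $e_k:=\sum_{j>k}\eps_j$. By the claim, at some time not larger than $t_k$ we have $v_K\leq c+e_k+2e^{r_{k+1}-x}$ in $\R^2$. The minimum of $1$ and $c+e_k+2e^{r_{k+1}-x+t}$ is a supersolution. Arguing in the same way from below, we get
\begin{equation}\label{limc}
|v_K-c|\leq e_k+2e^{r_{k+1}-x+t}\quad\hbox{for }t\geq t_k,\ K\geq k\geq k_1 .
\end{equation}

By Theorem~\ref{grad}, a subsequence of $(v_K)$ converges locally uniformly for $t>0$, with all its derivatives, to a smooth solution $u^c$. This solution satisfies \eqref{vK}, \eqref{limc} and $\|D^ju^c(\cdot,t)\|\leq c_jt^{-j}$ for $t\leq1$. Since $t_k$ and $e_k$ tend to $0$, \eqref{limc} gives the limit as $x\to+\infty$.

It remains to examine $t=0$. The solutions $S_tg_k^\pm$ are smooth up to $t=0$, with bounded derivatives. Their data coincide for $x\leq r_k$, hence so do all their time derivatives at $t=0$. By \eqref{vK}, $d:=u^c-S_tg_k^+$ is $O(t^l)$ for every $l$, uniformly for $x\leq r_k$. On unit balls of this half-plane we have the interpolation inequality $\|D^jd\|\leq C\|d\|^{1/2}\|d\|_{C^{2j}}^{1/2}$, so all the space derivatives of $d$ tend to $0$ with $t$. The space derivatives of $u^c$ are thus continuous up to $t=0$, and by the equation so are its time derivatives.
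\end{proof}

\subsection{The First-Order Case}

Without viscosity, an arbitrarily weak superlinearity is enough. We assume
\begin{itemize}
\item[(H1)] $H(p,q)=-p\,a(p,q)$, where $a\geq0$ is continuous and $\inf_pa(p,q)\to+\infty$ as $|q|\to+\infty$.
\end{itemize}
Examples are $H=-pq^2$ and $H=-p\log(2+p^2+q^2)$. The latter satisfies $(H_m)$ for every $m>1$.

\begin{theorem}\label{main-first}
Assume $\nu=0$ and {\rm(H1)}. The integers $n_k$ can be chosen in such a way that, for every $c\in[-1,1]$, $(CP)$ with the datum \eqref{datum} has a solution $u^c$ which, for every $t>0$, tends to $c$ as $x\to+\infty$.
\end{theorem}

One-sided bounds no longer give compactness, so we have to identify the solution after each step.

\begin{lemma}\label{relay1}
Let $k\geq3$, $\tau>0$ and $n_1,\dots,n_{k-1}$ be given. Let $L$ be a Lipschitz constant of $g_{k-1}^\pm$ and let $C_L$ be the maximum of $|H|$ on the closed ball of radius $L$. If $n_k$ is large enough then, for all $c\in[-1,1]$,
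$$
\|S_\tau g_k^c-g_{k-1}^c\|\leq(C_L+1)\tau,\qquad\hbox{and}\qquad S_tg_k^c=c\quad\hbox{for }x\geq r_{k+1},\ t\geq0 .
$$
\end{lemma}
\begin{proof}
Assumption (H1) is preserved by the change $u\mapsto-u$, so we only prove the upper bounds. Let $v:=S_tg_k^c$ and $n=n_k$. For a function $g$ we write $\hat g(x,y):=\sup_{x'\geq x}g(x',y)$.

If $g$ is bounded and Lipschitz, $\hat g$ is a stationary supersolution, since it is nonincreasing in $x$ and $H\geq0$ for $p\leq0$. Hence $v\leq\hat g_k^c$, and in particular $v\leq c$ for $x\geq r_{k+1}$.

On the lines $y=y_j:=(j+\frac14)/n$, $j\in\Z$, we have $\varphi_k=-1$. There $g_k^c=g_{k-1}^-$ for $x\leq r_k$, and $g_k^c\leq c=g_{k-1}^c$ for $x\geq r_k$. Setting $f:=\hat g_{k-1}^c$, we conclude that
\begin{equation}\label{lines}
v(x,y_j,t)\leq f(x,y_j)\quad\hbox{for all }x,j,t .
\end{equation}
The function $f$ is $L$-Lipschitz and $f\geq c$. Moreover $f\leq\max(c,g_{k-1}^-)$ for $x\geq r_{k-1}$, because the right-hand side is above $g_{k-1}^c$ and is nonincreasing in $x$ there, by \eqref{lowenv}.

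Let $V:=(r_{k+2}-r_{k-1})/\tau$, and choose $Q\geq L$ with $a(\cdot,Q)\geq V$. In the strip $y_j<y<y_{j+1}$ we consider
$$
b(x,y,t):=f(x,y_j)+Q(y-y_j)+2\theta_{k+1}(x+Vt).
$$
If a test function $\phi$ touches $b$ from below, then $\phi_y=Q$, $\phi_t=2V\theta_{k+1}'$ and $\phi_x\leq2\theta_{k+1}'\leq0$. Therefore $\phi_t-\phi_x\,a(\phi_x,Q)\geq0$, and $b$ is a supersolution.

Since $Q\geq L$, we have $b\geq f$, so $b\geq v$ on both sides of the strip by \eqref{lines}. At $t=0$, $b\geq c+2\geq1$ for $x\leq r_{k+1}$, while $b\geq c=g_k^c$ for $x\geq r_{k+1}$. Theorem~\ref{classical}(ii) gives $v\leq b$. At time $\tau$ the last term of $b$ vanishes for $x\geq r_{k-1}$. So, if $2Q/n\leq\tau$,
$$
v(\cdot,\tau)\leq f+\tau\leq\max(c,g_{k-1}^-)+\tau\quad\hbox{for }x\geq r_{k-1}.
$$
On the other hand, $v(\cdot,\tau)\leq g_{k-1}^++C_L\tau$ in $\R^2$ by \eqref{order} and \eqref{short}, and $g_{k-1}^+=g_{k-1}^c$ for $x\leq r_{k-1}$. The conclusion follows from the definition of $g_{k-1}^c$.
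\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-first}]
We take $n_1=n_2=1$. Given $n_1,\dots,n_{k-1}$, we set $\tau_k:=2^{-k-1}/(2C_L+1)$ and choose $n_k$ by Lemma~\ref{relay1} with $\tau=\tau_k$. By \eqref{short}, $\|S_{\tau_k}g_k^c-S_{\tau_k}g_{k-1}^c\|\leq2^{-k-1}$. Lemma~\ref{glue} provides a solution $u^c$ with $|u^c-c|\leq2^{-k-1}$ for $x\geq r_{k+1}$, $t\geq2^{-k}$ and $k\geq3$.
\end{proof}

\subsection{The critical exponents}

These examples extend to $N\geq3$ by adding variables on which neither $H$ nor the solutions depend. Together with Theorem~\ref{uni}, they give the announced thresholds.

\begin{corollary}
Let $N\geq2$ and $m\geq1$. Problem $(CP)$ has a unique solution for every $H$ satisfying $(H_m)$ and every $u_0\in C_b$ if and only if $m<3$ when $\nu=1$, and if and only if $m=1$ when $\nu=0$.
\end{corollary}

\begin{Remark}
Let $B$ be a planar Brownian motion. By It\^o's formula, for every $c\in(-1,1)$, the continuous processes $\mathcal Y_s=u^c(\sqrt2B_s,T-s)$ and $\mathcal Z_s=\sqrt2\,Du^c(\sqrt2B_s,T-s)$ given by Theorem~\ref{main-visc} solve
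$$
\mathcal Y_s=u_0(\sqrt2B_T)+2^{-3/2}\int_s^T\mathcal Z^1_r(\mathcal Z^2_r)^2\,dr-\int_s^T\mathcal Z_r\cdot dB_r .
$$
Unlike the non-uniqueness for backward equations found in \cite{DHB}, this one occurs among Markovian solutions with smooth bounded decoupling fields.
\end{Remark}

\section{Quadratic Hamiltonians and linear-quadratic games}\label{LQ}

From now on $\nu=0$ and $H$ is a quadratic form. We say that {\em comparison holds} if the inequality $u\leq v$ of Theorem~\ref{classical}(i) is true for every $g\in C_b$. We work in linear coordinates in which a difference of two squares is written as a product.

\subsection{The comparison principle}

\begin{theorem}\label{comp}
Comparison holds if and only if $H$ is semidefinite. If $H$ is indefinite, there is a smooth bounded $u_0$ for which $(CP)$ has no bounded continuous solution in $\R^N\times[0,1]$.
\end{theorem}
\begin{proof}
The semidefinite case is contained in \cite[Theorem 2.1 and the subsequent remarks]{DL1}, which gives comparison for $H(p)=\pm|\Sigma p|^2$, $\Sigma$ being any constant matrix, between sub and supersolutions of at most quadratic growth.

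If comparison holds, the two half-relaxed limits of $S_th_R^+$ as $R\to+\infty$ coincide and define a continuous solution. It is therefore enough to prove the second statement. We may assume that the equation is $u_t+u_xu_y=0$, up to a quadratic form in further derivatives, which vanishes on all the barriers used below.

Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,+\infty)$, and let $u_0:=\eta(ye^{-x})$. Suppose that $u$ is a solution up to $t=1$, and let $\eps>0$. The function $\eta(1+y/\eps)\geq u_0$ is a Lipschitz stationary solution. Letting $\eps\to0$, we get $u\leq0$ for $y<0$.

Next, for $t<1$, let $w:=(1-e^x)^+$ on the curve $y=\eps+(1-t)e^x$, and $w:=0$ elsewhere. Suppose that $\phi$ touches $w$ from above. At a point where $w=0$, the first derivatives of $\phi$ vanish. At a point where $w>0$, differentiating along the curve gives
$$
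\phi_t=e^x\phi_y,\qquad\phi_x=-e^x-(1-t)e^x\phi_y ,
$$
so that $\phi_t+\phi_x\phi_y=-(1-t)e^x\phi_y^2\leq0$. Thus $w$ is a subsolution. The function $g:=\eta(y/(\eps+e^x))$ is Lipschitz and $w(\cdot,0)\leq g\leq u_0$. Hence $w\leq u$ by Theorem~\ref{classical}(i). Letting $t\to1$ and then $\eps\to0$, we find $u(x,0,1)\geq1-e^x>0$ for $x<0$. This contradicts the continuity of $u$.
\end{proof}

\subsection{Non-uniqueness of continuous solutions}

\begin{theorem}\label{main-LQ}
If $H$ has at least two positive and two negative eigenvalues, there is a smooth bounded $u_0$ for which $(CP)$ has two solutions which differ at every positive time.
\end{theorem}

It suffices to consider
\begin{equation}\label{game}
u_t+D_xu\cdot D_yu=0,\qquad x=(x_1,x_2)\in\R^2,\quad y=(y_1,y_2)\in\R^2 .
\end{equation}
A constant now crosses an oscillating zone only if it is present at both ends of the zone. We begin with the corresponding cell problem. For a function $G(\xi,Y)$ of two real variables, we call $\xi$ {\em flat} if $G(\xi,\cdot)$ is constant.

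\begin{lemma}\label{cell}
Let $G$ be bounded, Lipschitz and $2\pi$-periodic in $Y$, and assume that $\xi$ is flat for all large $|\xi|$. The solution of
$$
U_s+U_\xi U_Y=0,\qquad U(\cdot,\cdot,0)=G,
$$
converges uniformly as $s\to+\infty$ to a function $TG$ of $\xi$ alone. Moreover:
\begin{itemize}
\item[(a)] $TG(\xi)=G(\xi,\cdot)$ if $\xi$ is flat.
\item[(b)] If $\xi'<\xi''$ are flat for two such functions $G$ and $\tilde G$, then on $[\xi',\xi'']$ we have $|TG-T\tilde G|\leq\sup_{[\xi',\xi'']\times\R}|G-\tilde G|$.
\item[(c)] If $G=c$ on $\{\xi',\xi''\}\times\R$ and on a segment $[\xi',\xi'']\times\{Y_0\}$, then $TG=c$ on $[\xi',\xi'']$.
\end{itemize}
\end{lemma}
\begin{proof}
Functions of $\xi$ alone, or of $Y$ alone, are stationary solutions. Hence $\max_YU$ decreases and $\min_YU$ increases with $s$, and $U=G$ at flat points. Denote the limits of $\max_YU$ and $\min_YU$ by $\overline W\geq\underline W$. They are Lipschitz, and the convergence is uniform. We have to show that they are equal.

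We use the scaling argument of B\'enilan and Crandall \cite{BC}. For $\lambda>1$, $\lambda U(\xi,Y,\lambda s)$ is the solution with datum $\lambda G$, so that $|U(\cdot,\lambda s)-U(\cdot,s)|\leq2(\lambda-1)\|G\|$. Consequently, along some sequence of times, $U$ converges uniformly to a {\em stationary} solution $W$, with $\max_YW=\overline W$ and $\min_YW=\underline W$.

Suppose that $J$ is a component of $\{\overline W>\underline W\}$. It is a bounded open interval. Each point of $J$ has a neighbourhood $I$ such that $\sup_IW(\cdot,Y_0)\leq\inf_I\overline W$ for some $Y_0$. Let $[\xi',\xi'']\subset I$, and let $\ell$ be the affine function equal to $\overline W$ at $\xi'$ and $\xi''$. Then $W\leq\ell$ on the boundary of the rectangle $[\xi',\xi'']\times[Y_0,Y_0+2\pi]$. In this rectangle we set
$$
b:=\ell+\frac{(\xi-\xi'+1)(Y-Y_0+1)}{s}\quad\hbox{or}\quad b:=\ell+\frac{(\xi''-\xi+1)(Y_0+2\pi-Y+1)}{s},
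$$
according to whether $\ell'\geq0$ or $\ell'<0$. Then $b_s+b_\xi b_Y$ is equal to $\ell'(\xi-\xi'+1)/s$ or to $-\ell'(\xi''-\xi+1)/s$, respectively, and is nonnegative. Since $b\geq\ell$ and $b\to+\infty$ as $s\to0$, Theorem~\ref{classical}(ii) gives $W\leq b$ for all $s>0$. Thus $\overline W\leq\ell$ on $[\xi',\xi'']$.

This shows that $\overline W$ is convex in $J$. The same argument applied to the solution $-W(\xi,-Y)$ shows that $\underline W$ is concave in $J$. Then $\overline W-\underline W$ is convex and positive in $J$ and vanishes at its ends, which is absurd.

Property (a) is now clear, and (b) follows by comparison in the strip $\xi'<\xi<\xi''$. For (c), let $L$ be a Lipschitz constant of $G$. Comparison in the same strip with $c\pm L\,{\rm dist}(Y,Y_0+2\pi\Z)$ gives $U(\xi,Y_0,s)=c$.
\end{proof}

When $G$ depends on further variables, we apply $T$ with these variables frozen. Since $T$ is a contraction which commutes with translations, it does not increase Lipschitz constants.

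\begin{lemma}\label{hom}
Let $G(x,y,Y)$ be bounded and Lipschitz in $\R^2\times\R^2\times\R$, $2\pi$-periodic in $y_1,y_2,Y$, and independent of $Y$ for large $|x|$. Let $i\in\{1,2\}$ and let $T$ act on the variables $(x_i,Y)$. For $\eps>0$, if $s$ and then $n$ are large enough, the semigroup of \eqref{game} satisfies
$$
\big\|S_{s/n}[G(x,y,ny_i)]-TG\big\|\leq\eps .
$$
\end{lemma}
\begin{proof}
Let $U(x,y,Y,s)$ solve $U_s+U_{x_i}U_Y=0$ in $\R^5$ with datum $G$. A viscosity inequality which involves no derivative in some variable holds for each fixed value of that variable, so Lemma~\ref{cell} applies to the slices of $U$. The function $\max_YU-\min_YU$ is continuous, periodic in $y$ and compactly supported in $x$, and it decreases to $0$ as $s\to+\infty$. By Dini's theorem, $\|U(\cdot,s)-TG\|\leq\eps/2$ for large $s$.

Let $L$ be a Lipschitz constant of $G$, hence of $U(\cdot,s)$. The function $w:=U(x,y,ny_i+z,nt)$ satisfies $|w_t+D_xw\cdot D_yw|\leq L^2$ in the viscosity sense, and so does its slice $z=0$. By comparison, this slice differs from $S_t[G(x,y,ny_i)]$ by at most $L^2t$. We take $t=s/n$ with $n\geq2L^2s/\eps$.
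\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-LQ}]
We set $(\xi_k,\omega_k)=(x_1,y_1)$ for odd $k$ and $(\xi_k,\omega_k)=(x_2,y_2)$ for even $k$, and $|x|_\infty=\max(|x_1|,|x_2|)$.

\smallskip
{\em Step 1. The datum.} For $k\geq1$, let $\alpha_k,\beta_k:\R\to[0,1]$ be smooth, with derivatives bounded independently of $k$, and such that
\begin{itemize}
\item $\alpha_k(r)=1$ if $5k\leq|r|\leq5k+1$, and $\alpha_k(r)=0$ unless $5k-1<|r|<5k+2$;
\item $\beta_k(r)=1$ if $|r|\leq5k+5$, and $\beta_k(r)=0$ if $|r|\geq5k+6$.
\end{itemize}
The function $\chi_k(x):=\beta_k(\xi_k)\alpha_k(\xi_{k+1})$ vanishes unless $5k-1<|x|_\infty<5k+6$. It is supported in two bars parallel to the $\xi_k$-axis, whose ends lie in the two bars of the next generation. With $\pi_0=1$ and $\pi_k=\prod_{j\leq k}(1-\chi_j)$, the datum is
$$
u_0(x,y):=\sum_{k\geq1}\pi_{k-1}(x)\chi_k(x)\sin(n_k\omega_k),
$$
for integers $n_k$ chosen in Step 4. It is smooth and bounded by $1$.

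For $c=\pm1$ and $K\geq1$, we introduce
$$
F_K(x,Y_1,\dots,Y_K):=\sum_{k\leq K}\pi_{k-1}\chi_k\sin Y_k+c\,\pi_K\,\alpha_{K+1}(\xi_K).
$$
Let $T_k$ be the operator $T$ acting on $(\xi_k,Y_k)$. We define functions $G_{k,K}$ of $(x,Y_1,\dots,Y_k)$ by $G_{K,K}:=F_K$ and $G_{k-1,K}:=T_kG_{k,K}$. By (a) and downward induction,
\begin{equation}\label{P1}
G_{k,K}(x,\cdot)=F_K(x,\cdot)\quad\hbox{if }(\pi_{j-1}\chi_j)(x)=0\hbox{ for }k<j\leq K .
\end{equation}
In particular all points with $|x|$ large are flat, so that these functions are well defined. They are bounded by $1$ and Lipschitz in each variable, uniformly in $k$ and $K$.

\smallskip
{\em Step 2. For $K>k$, $G_{k,K}$ is independent of $Y_k$ when $|x|_\infty\geq5k+13$.} Let $D:=\{|x|_\infty<5k+7\}$. Outside $D$, $F_K$ does not depend on $Y_k$. For $j\geq k+2$, \eqref{P1} shows that the points of $\partial D$ are flat for $T_j$, so $T_j$ preserves this property by (b). Hence $G_{k+1,K}$ does not depend on $Y_k$ outside $D$.

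The operator $T_{k+1}$ acts along the lines on which $\xi_k$ is constant. If $|\xi_k|\geq5k+7$, such a line does not meet $D$. If $|\xi_k|<5k+7$, all the $\chi_j$ vanish at the two points of the line where $|\xi_{k+1}|=5k+13$. These points are flat by \eqref{P1}, and we conclude by (b) applied beyond them.

\smallskip
{\em Step 3. The constant is transmitted.} Set
$$
E_k:=\{|\xi_k|\leq5k+6,\ \ 5k\leq|\xi_{k+1}|\leq5k+1\}.
$$
We prove by downward induction that, for $1\leq k\leq K+1$ and $x\in E_k$,
\begin{equation}\label{P3}
G_{k-1,K}=c\quad\hbox{if $k=1$, or $|\xi_{k+1}|=5k+1$, or $\sin Y_{k-1}=c$.}
\end{equation}
In $E_k$ we have $\chi_j=0$ for $j\leq k-2$, and also $\chi_{k-1}=0$ if $|\xi_{k+1}|=5k+1$. For $k=K+1$, \eqref{P3} follows since $F_K=\chi_K\sin Y_K+(1-\chi_K)c$ in $E_{K+1}$.

Assume \eqref{P3} for $k+1$. Consider a segment $|\xi_k|\leq5k+6$ of $E_k$, with $\xi_{k+1}$ and $Y_{k-1}$ as in \eqref{P3}, and choose $Y_k$ with $\sin Y_k=c$.
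\begin{itemize}
\item Where $|\xi_k|\leq5k+5$, we have $\chi_k=1$, so $\pi_j=0$ for $j\geq k$. By \eqref{P1}, $G_{k,K}=F_K=c$.
\item The rest of the segment lies in $E_{k+1}$, where $G_{k,K}=c$ by the induction hypothesis.
\item At the two ends, the induction hypothesis gives $G_{k,K}=c$ for {\em all} values of $Y_k$.
\end{itemize}
Property (c) then yields \eqref{P3} for $k$. In particular $G_{0,K}=c$ in $E_1$.

\smallskip
{\em Step 4. Conclusion.} By Ascoli's theorem, along a subsequence $K\to+\infty$, each $G_{k,K}$ converges locally uniformly to a Lipschitz function $G_k$. By Step 2, (a) and (b), we have $G_{k-1}=T_kG_k$. Set
$$
g_k^c(x,y):=G_k(x,n_1\omega_1,\dots,n_k\omega_k).
$$
By \eqref{P1}, $g_k^c=u_0$ for $|x|_\infty\leq5k+4$.

Given $n_1,\dots,n_{k-1}$, we apply Lemma~\ref{hom} to $G_k(x,n_1\omega_1,\dots,n_{k-1}\omega_{k-1},Y)$, for both values of $c$. We obtain $n_k$ and an arbitrarily small $\tau_k$ with $\|S_{\tau_k}g_k^c-g_{k-1}^c\|\leq2^{-k-2}$. By \eqref{short}, we may also require $\tau_k\leq2^{-k}$ and $\|S_{\tau_k}g_{k-1}^c-g_{k-1}^c\|\leq2^{-k-2}$.

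Lemma~\ref{glue} now provides solutions $u^c$ with datum $u_0$ such that $\|u^c(\cdot,t)-S_tg_0^c\|\leq\frac12$ for $t\geq1$. The function $g_0^c$ depends only on $x$, so it is stationary, and it is equal to $c$ in $E_1$. Therefore $u^{1}\geq\frac12$ and $u^{-1}\leq-\frac12$ for $x\in E_1$ and $t\geq1$. Both solutions are in $BUC$ at positive times, so if they agreed at one such time they would agree at all later times. Hence they differ at every $t>0$.
\end{proof}

\begin{Remark}
For the other indefinite forms, for instance when $N=2$ or $3$, Theorem~\ref{comp} shows that comparison and existence fail. We do not know whether two continuous solutions with the same datum can exist.
\end{Remark}

\appendix
\section{Gradient Estimate}

The following bound does not depend on $H$. It is obtained by the well-known two-point maximum principle, as in Ishii and Lions \cite{IL} and Andrews and Clutterbuck \cite{AC}. We include the short proof.

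\begin{theorem}\label{grad}
Let $\nu=1$, and let $g\in BUC$ with $|g|\leq M$. Then $\|DS_tg\|\leq M/\sqrt{\pi t}$. For Equation~\eqref{cubic} and $M=1$, $S_tg$ is smooth for $t>0$, and $\|D^jS_tg\|\leq c_j\min(t,1)^{-j}$, where $c_j$ depends only on $j$.
\end{theorem}
\begin{proof}
By approximation we may assume that $g$ and $H$ are smooth and that $g$ has bounded derivatives. Since $\|DS_tg\|\leq\|Dg\|$, we may truncate $H$ and assume that it is Lipschitz. Then $u=S_tg$ is smooth with bounded derivatives \cite{LSU}.

The function $\omega(r,t):=2M\erf\big(r/(4\sqrt t)\big)$ solves $\omega_t=4\omega_{rr}$, and $\omega_r\leq M/\sqrt{\pi t}$. If the inequality $u(z,t)-u(z',t)\leq\omega(|z-z'|,t)$ fails, then for some $\eps>0$ and all small $\beta>0$ the function
$$
u(z,t)-u(z',t)-\omega(|z-z'|,t)-\eps t-\beta(|z|^2+|z'|^2)
$$
has a positive supremum. It is attained at a point with $t>0$ and $z\neq z'$, because $u$ is Lipschitz and $\omega\to2M$ as $t\to0$, uniformly for $r$ bounded away from $0$. At this point $\beta(|z|^2+|z'|^2)\leq2M$, hence $|Du(z)-Du(z')|=2\beta|z+z'|=O(\sqrt\beta)$.

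Let $e=(z-z')/|z-z'|$. Taking second derivatives in the direction $(e,-e)$ and in the directions $(e',e')$ with $e'\perp e$, we get $\Delta u(z)-\Delta u(z')\leq4\omega_{rr}+4N\beta$. The equation then gives $\omega_t+\eps\leq4\omega_{rr}+O(\sqrt\beta)$, a contradiction for small $\beta$. This proves the first estimate.

For Equation~\eqref{cubic} and $t_0\leq1$, the function
$$
v(z,s):=t_0^{-1/2}\big(u(z_0+t_0z,t_0+t_0^2s)-u(z_0,t_0)\big)
$$
solves \eqref{cubic} and satisfies $|Dv|\leq1$ for $-\frac12<s\leq0$. Each first space derivative of $v$ is thus a bounded solution of a heat equation with bounded drift. Interior $L^p$ and Schauder estimates \cite{LSU} bound all the higher derivatives of $v$ at $(0,0)$ by universal constants, so $|D^ju(z_0,t_0)|\leq c_jt_0^{-j}$. The case $t_0>1$ follows from the semigroup property.
\end{proof}

\end{document}
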